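\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\tr}{\mathsf T}

\begin{document}
\title{Exceptional Circulations in the $n$-Vortex Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vortex form of Smale's sixth problem asks whether $n$ point vortices with positive circulations have finitely many relative equilibria up to similarity. We prove this for every $n$ and all circulations outside an algebraic set of codimension greater than $\eps\sqrt n$, where $\eps>0$ is an absolute constant. The set is a union of intersections of quadrics with coefficients $0,\pm1$, which are read off from the tropicalization of a curve of solutions. It follows that finiteness is generic on every subvariety of codimension at most $\eps\sqrt n$ that contains a positive vector. The circulations inside this algebraic set remain undecided.
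\end{abstract}

\maketitle

\section{Introduction}

Tropical geometry gives a way to prove that a system of algebraic equations has finitely many solutions. An infinite solution set contains a curve, and the orders of the coordinates at the ends of this curve form a balanced system of integer vectors. Each end also forces conditions on the parameters of the equations. One then has to show that few parameters satisfy the conditions of all the ends at once.

The best known use of this method concerns Smale's sixth problem \cite{Smale}, on the finiteness of relative equilibria of $n$ gravitating bodies. Albouy and Kaloshin \cite{AK} treated five bodies outside a set of masses of codimension two, and Jensen and Leykin \cite{JL} gave a tropical proof for five generic masses. Recent preprints treat six arbitrary positive masses \cite{Tomar}, and any number of masses that are generic, or generic on a hyperplane \cite{LL}.

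The same question is asked for point vortices in the plane, whose relative equilibria are also called vortex crystals \cite{Aref}. O'Neil \cite{ONeil} studied equilibria, translating configurations and collinear relative equilibria for generic circulations. For positive circulations, finiteness is due to Hampton and Moeckel \cite{HM} when $n=4$ and to Yu and Zhu \cite{YZ} when $n=5$. Roberts \cite{Roberts} found a continuum of five vortices, one of them negative. To our knowledge, for neither force law was the set of parameters with infinitely many solutions known to have a codimension that grows with $n$.

Here we prove such a bound for vortices. Call $\G\in\C^n$ \emph{admissible} if no nonempty subset of its entries sums to zero. Every positive vector is admissible. Call an admissible $\G$ \emph{exceptional} if the complex equations \eqref{eq:main} of relative equilibria have infinitely many solutions up to rotation. For partitions $P,Q$ of $[n]=\{1,\dots,n\}$ put
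\[
L(x)=\sum_{i<j}x_ix_j,\qquad L_P(x)=\sum_{i<j,\ i\sim_Pj}x_ix_j,\qquad F_{P,Q}=L_P+L_Q-L .
\]
The zero set of $F_{P,Q}$ is a \emph{partition quadric}. The tropicalization of a curve of solutions is encoded by finitely many pairs $(P,Q)$, its \emph{cuts} (Definition \ref{defn:cut}). The first result is the condition imposed by one cut.

\begin{thm}[Theorem \ref{thm:cut}]
If $\G$ is admissible and $(P,Q)$ is a cut of a curve of solutions, then $F_{P,Q}(\G)=0$.
\end{thm}

The main result says that the cuts together impose many independent conditions.

\begin{thm}[Theorem \ref{thm:main}]
There is an absolute constant $\eps>0$ with the following property. For $n\ge2$, let $\Sigma_n\subset\C^n$ be the union of those intersections of partition quadrics that have codimension greater than $\eps\sqrt n$. Then every exceptional vector lies in $\Sigma_n$. In particular, positive circulations outside $\Sigma_n$ have finitely many relative equilibria up to similarity.
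\end{thm}

This settles generic finiteness for every $n$, and also generic finiteness after imposing arbitrary algebraic constraints of codimension up to $\eps\sqrt n$ (\S\ref{sec:applications}). It falls short of the statement for all positive circulations. For example, we claim nothing about identical vortices.

The proof does not classify the possible ends. It uses the balancing condition only through a statement about families of partitions (Theorem \ref{thm:balanced}), which is in the spirit of Fisher's inequality and of Deza's theorem on equidistant codes \cite{Deza}.

\section{Preliminaries}

\subsection{Relative equilibria}
Vortices with real circulations $\G_i$ at distinct points $z_i\in\C$ move according to
\[
2\pi\sqrt{-1}\;\frac{d\bar z_i}{dt}=\sum_{j\ne i}\frac{\G_j}{z_{ij}},\qquad z_{ij}=z_i-z_j .
\]
A \emph{relative equilibrium} is a configuration that rotates rigidly with nonzero angular velocity. After a translation and a dilation, this means that $\sum_{j\neq i}\G_j/z_{ij}=\pm\bar z_i$ for all $i$, with a common sign. Setting $w_i=\pm\bar z_i$, we obtain
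\begin{equation}\label{eq:main}
w_i=\sum_{j\ne i}\frac{\G_j}{z_{ij}},\qquad z_i=\sum_{j\ne i}\frac{\G_j}{w_{ij}}\qquad(i\in[n]).
\end{equation}

From now on $z$ and $w$ are independent complex unknowns with all $z_{ij}w_{ij}\ne0$, and $\G$ may be complex. The equations are invariant under the complex rotations $(z,w)\mapsto(tz,t^{-1}w)$. Let $\mathcal S_\G$ be the variety of solutions with $z_{12}=1$. It meets every orbit exactly once. If $\mathcal S_\G$ is finite, then there are finitely many relative equilibria up to similarity. If it is infinite, then it contains an irreducible algebraic curve, which we call a \emph{curve of solutions}.

\subsection{Tropicalization of a curve of solutions}
Let $C$ be a curve of solutions and $\overline C$ its smooth projective model. At a point $p\in\overline C$, the orders of vanishing $v_p(z_{ij})$ and $v_p(w_{ij})$ define two trees with leaves $[n]$, as in the Newtonian problem \cite{AK,LL,Tomar}. We slice the two trees at opposite heights.

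A partition is \emph{trivial} if it is the coarsest one (a single block) or the finest one (all singletons). It is \emph{trivial on} $O\subset[n]$ if its restriction to $O$ is trivial.

\begin{defn}\label{defn:cut}
For $p\in\overline C$ and $h\in\mathbb Z+\frac12$, define partitions $P,Q$ by
\[
i\sim_Pj\iff v_p(z_{ij})>h,\qquad i\sim_Qj\iff v_p(w_{ij})>-h .
\]
The pair $(P,Q)$ is a \emph{cut} of $C$ unless one of the two partitions is the coarsest and the other is the finest. Cuts are listed once for each $(p,h)$.
\end{defn}

There are finitely many cuts, since $p$ must be a zero or pole of some $z_{ij}$ or $w_{ij}$, and then $h$ is bounded. A finite list of pairs $(P_c,Q_c)$ is called \emph{balanced} if $\sum_cF_{P_c,Q_c}=0$ as a polynomial.

\begin{lem}\label{lem:balancing}
The cuts of $C$ form a balanced list.
\end{lem}

\begin{proof}
Fix $i\ne j$ and $p$, and put $a=v_p(z_{ij})$, $b=v_p(w_{ij})$. The coefficient of $x_ix_j$ in the form attached to $(p,h)$ is $\one_{h<a}-\one_{h<-b}$. It is zero when $(p,h)$ gives no cut, and its sum over all $h$ is $a+b$. Finally, $\sum_pv_p(z_{ij}w_{ij})=0$.
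\end{proof}

\section{Partition quadrics}

This section does not use the vortex equations. We show that if the quadrics of a balanced list meet in small codimension, then all its partitions are trivial on one large set.

\subsection{Restriction to a tangent space}

\begin{lem}\label{lem:tangent}
Suppose that some real quadratic forms vanish on an irreducible variety $X\subset\C^n$ of codimension $r$. Then there is a subspace $T\subset\R^n$ of codimension at most $2r$ on which their restrictions span a space of dimension at most $r$.
\end{lem}

\begin{proof}
Let $T'$ be the tangent space of $X$ at a smooth point $\gamma$. If a quadratic form $F$ vanishes on $X$, then $dF_\gamma$ lies in the $r$-dimensional annihilator of $T'$. Suppose also that $dF_\gamma=0$. Differentiating $F(\gamma(t))=0$ twice along arcs in $X$ through $\gamma$ gives $F|_{T'}=0$. Hence the restrictions to $T'$ span a space of dimension at most $r$. Take $T=T'\cap\R^n$.
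\end{proof}

\subsection{Balanced lists}

\begin{thm}\label{thm:balanced}
There is an absolute constant $\eps_0>0$ with the following property. Let $(P_c,Q_c)$ be a balanced list on $[n]$, and let $k$ be an integer with $1\le k\le\eps_0\sqrt n$. Suppose that $T\subset\R^n$ has codimension at most $k$, and that the forms $F_{P_c,Q_c}|_T$ span a space of dimension at most $k$. Then there is a set $O\subset[n]$ with $|O|\ge4n/5$ on which every $P_c$ and every $Q_c$ is trivial.
\end{thm}

The proof needs some notation and two lemmas. Fix a set $O\subset[n]$ of size $m\ge4$, and restrict all partitions to $O$. The restricted list is still balanced. Vectors and matrices are indexed by $O$, and matrices carry the inner product $\langle A,A'\rangle=\sum A_{ij}A'_{ij}$ and its norm. For $b\subset O$, write $\one_b$ for the indicator vector and $D_b$ for the diagonal matrix with diagonal $\one_b$. Let $V_O\subset\R^O\subset\R^n$ be the space of vectors with sum zero, and let $\Pi$ be the orthogonal projection of $\R^O$ onto $V_O$.

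Call a block \emph{large} if it has more than $m/2$ elements. For each $c$, list the blocks of $P_c$ and of $Q_c$, replace every large block by its complement in $O$, and discard the sets with fewer than two elements. Let $\B_c$ be the resulting list, with repetitions, and put
\[
g_c=\Big(\sum_{b\in\B_c}|b|^2\Big)^{1/2}.
\]
Every $b\in\B_c$ satisfies $2\le|b|\le m/2$, and every point lies in at most four members of $\B_c$. In particular $g_c^2\le2m^2$.

Let $D'_c$ be the sum of the matrices $D_u$ over the complements $u$ of the large blocks, of which there are at most two. Put
\[
G_c=\sum_{b\in\B_c}(\one_b\one_b^\tr-D_b)+2D'_c .
\]
For $x\in V_O$, the sums of $x$ over a set and over its complement have the same square. Therefore
\begin{equation}\label{eq:G}
2F_{P_c,Q_c}(x)=x^\tr G_cx+\kappa_c\|x\|^2\qquad(x\in V_O),
\end{equation}
where $\kappa_c$ is one minus the number of large blocks. The matrix $G_c$ has nonnegative entries. It is zero exactly when $P_c$ and $Q_c$ are both trivial on $O$. It has at most $g_c^2+2$ nonzero rows.

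Let $\mathcal W$ be the space of symmetric matrices with zero diagonal and zero row sums. Its orthogonal complement among symmetric matrices is spanned by the diagonal matrices and the matrices $a\one_O^\tr+\one_Oa^\tr$. (Projection onto $\mathcal W$ is the $\mathcal U$-centering of \cite{SR}.) Let $H_b$ be the projection of $\one_b\one_b^\tr$ onto $\mathcal W$. It vanishes for singletons and does not change when $b$ is replaced by its complement. Hence balancing gives
\begin{equation}\label{eq:sumH}
\sum_cH_c=0,\qquad\text{where } H_c=\sum_{b\in\B_c}H_b .
\end{equation}
For $s=|b|$ with $2\le s\le m/2$, set
\[
\eta_b=\frac{2(s-1)}{m-2}\le\min\Big(1,\frac{4s}m\Big),\qquad
\tau_b=\frac{s(s-1)}{(m-1)(m-2)}\le\frac{4s^2}{m^2}.
\]
The off-diagonal entries of $H_b$ are
\[
(H_b)_{ij}=\one_b(i)\one_b(j)-\tfrac12\eta_b\big(\one_b(i)+\one_b(j)\big)+\tau_b ,
\]
as one checks by summing a row. Since $H_b=\Pi H_b\Pi$, it follows that
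\begin{equation}\label{eq:Hb}
H_b=\Pi\big(\one_b\one_b^\tr-(1-\eta_b)D_b-\tau_bI\big)\Pi .
\end{equation}
Finally, for a matrix $Y$ put $S_c(Y)=\sum_{b\in\B_c}|\langle Y,H_b\rangle|$.

The first lemma says that the matrices $H_b$ of a balanced list cannot concentrate in any one direction.

\begin{lem}\label{lem:spread}
For every $c$ we have $\|H_c\|^2\ge(\frac18-\frac8{\sqrt m})g_c^2$. For every matrix $Y$,
\[
\sum_cS_c(Y)\le6\,m^{-1/4}\,\|Y\|\sum_cg_c .
\]
\end{lem}

\begin{proof}
Let $b,b'$ have sizes $s,s'\in[2,m/2]$. Put $\nu=|b\cap b'|$ and $\mu=(s-1)(s'-1)/(m-2)$. Summing the entries of $H_b$ over $b'\times b'$ gives
\[
\langle H_b,H_{b'}\rangle=\nu(\nu-1)-2\nu\mu+\mu\,\frac{ss'}{m-1}\ \ge\ \nu(\nu-1)-2\nu\mu+\mu^2 .
\]
The right side is at least $-2\nu\mu$. It also equals $(\nu-\mu)^2-\nu$, so it is at least $-\nu$. Taking the geometric mean of the two bounds,
\[
\langle H_b,H_{b'}\rangle\ge-\nu\sqrt{2\mu}\ge-2\nu\sqrt{ss'/m}.
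\]
Every point lies in at most four members of each list, so Cauchy--Schwarz gives
\[
\sum_{b\in\B_c}\sum_{b'\in\B_{c'}}|b\cap b'|\sqrt{|b||b'|}
=\sum_{i\in O}\Big(\sum_{b\ni i}\sqrt{|b|}\Big)\Big(\sum_{b'\ni i}\sqrt{|b'|}\Big)\le4g_cg_{c'} .
\]
Consequently, for any set $\mathcal A$ of pairs in $\B_c\times\B_{c'}$,
\begin{equation}\label{eq:acute}
\sum_{(b,b')\in\mathcal A}\langle H_b,H_{b'}\rangle\ge-\frac{8g_cg_{c'}}{\sqrt m}.
\end{equation}
For $b=b'$ the formula for the inner product becomes
\[
\|H_b\|^2=\frac{s(s-1)(m-s)(m-s-1)}{(m-1)(m-2)}\ge\frac{s^2}8 .
\]
Applying \eqref{eq:acute} to the cross terms of $\|H_c\|^2$ proves the first claim.

For the second claim, let $X$ be the sum of those $H_b$, over all $c$ and all $b\in\B_c$, for which $\langle Y,H_b\rangle>0$. Let $X'$ be the sum of the others. By \eqref{eq:sumH} we have $X'=-X$. By \eqref{eq:acute},
\[
\|X\|^2=-\langle X,X'\rangle\le\frac8{\sqrt m}\Big(\sum_cg_c\Big)^2 .
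\]
Since $\sum_cS_c(Y)=2\langle Y,X\rangle$ and $2\sqrt8<6$, the claim follows.
\end{proof}

We now bring in $T$. Let $T_O=T\cap V_O$, let $\Pi_T$ be the orthogonal projection onto $T_O$, and let $\Pi_N=\Pi-\Pi_T$. The projection $\Pi_N$ has rank at most $k$. Let $\LL_O$ be the span of $\Pi_T$ and all the matrices $\Pi_TG_c\Pi_T$. By \eqref{eq:G}, we may identify $\LL_O$ with the span of the quadratic forms $\|x\|^2$ and $F_{P_c,Q_c}$ on $T_O$. Thus $\dim\LL_O\le k+1$. Write $\rho$ for the orthogonal projection of the space of matrices onto $\LL_O$.

Let $\ell$ be the diagonal of $\Pi_N$, regarded as a vector, and let $\lambda=\Pi\ell$. The entries of $\ell$ lie in $[0,1]$ and have sum at most $k$, so $\|\lambda\|^2\le k$. Hence the matrices
\[
Y_1=\Pi_N,\qquad Y_2=\lambda\lambda^\tr/\sqrt k
\]
both have norm at most $\sqrt k$. The second lemma says that every pair with large $g_c$ is detected by $\LL_O$, $Y_1$ or $Y_2$.

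\begin{lem}\label{lem:detect}
There is an absolute constant $K\ge1$ such that, if $m\ge K^2k^2$ and $g_c\ge K\sqrt k$, then
\[
g_c\le K\big(\|\rho H_c\|+S_c(Y_1)+S_c(Y_2)\big).
\]
\end{lem}

\begin{proof}
We drop the index $c$, and write $\lesssim$ for an inequality up to an absolute factor that does not depend on $K$. Put
\[
Z=\sum_b\one_b\one_b^\tr,\qquad D=\sum_bD_b,\qquad E=\sum_b(\eta_bD_b-\tau_bI).
\]
Then $G=Z-D+2D'$, and $H=\Pi(Z-D+E)\Pi$ by \eqref{eq:Hb}. We have
\[
\Big\|\sum_b\eta_bD_b\Big\|^2\le4\sum_b\eta_b^2|b|\le\frac{32g^2}m,\qquad
\sum_b\tau_b\le\frac{4g^2}{m^2}\le8 .
\]
As $g\le\sqrt2\,m$, this gives $\|E\|\lesssim g/\sqrt m$.

\emph{Step 1.} We compare $H$ with $\rho H$. The complement of a large block has at most $\max(1,g)=g$ elements, so $\|D'\|\le2\sqrt g$. Since $\Pi_TG\Pi_T\in\LL_O$ and $\rho H=\rho(\Pi_TH\Pi_T)$, we get
\[
\|\Pi_TH\Pi_T-\rho H\|\le\|E-2D'\|\lesssim g/\sqrt m+\sqrt g .
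\]
Next, $H-\Pi_TH\Pi_T=\Pi_NH+\Pi_TH\Pi_N$ has norm at most
\[
2\|\Pi_NH\|\le2\big(\|\Pi_NZ\|+\|\Pi_ND\|+\|E\|\big).
\]
The entries of $D$ are at most $4$, so $\|\Pi_ND\|\le4\sqrt k$. The $i$th column of $\Pi_NZ$ is $\sum_{b\ni i}\Pi_N\one_b$, so
\[
\|\Pi_NZ\|^2\le4\sum_b|b|\,\|\Pi_N\one_b\|^2\le4g\beta,\qquad
\beta:=\Big(\sum_b\|\Pi_N\one_b\|^4\Big)^{1/2}.
\]
If $K$ is large, then $\|H\|\ge g/3$ by Lemma \ref{lem:spread}. We combine these estimates and use $\sqrt{g\beta}\le\delta g+\beta/\delta$ with a small absolute $\delta$. The result is
\begin{equation}\label{eq:step1}
g\lesssim\|\rho H\|+\beta+g/\sqrt m+\sqrt g+\sqrt k .
\end{equation}

\emph{Step 2.} We bound $\beta$. Pairing \eqref{eq:Hb} with $Y_1$ gives
\begin{align*}
\|\Pi_N\one_b\|^2&=\langle Y_1,H_b\rangle+(1-\eta_b)\,\ell^\tr\one_b+\tau_b\operatorname{rank}\Pi_N\\
&\le|\langle Y_1,H_b\rangle|+|\lambda^\tr\one_b|+3k|b|/m .
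\end{align*}
Pairing \eqref{eq:Hb} with $Y_2$ gives
\[
(\lambda^\tr\one_b)^2=\sqrt k\,\langle Y_2,H_b\rangle+(1-\eta_b)\sum_{i\in b}\lambda_i^2+\tau_b\|\lambda\|^2 .
\]
Summing the last identity over $b$, we find $\sum_b(\lambda^\tr\one_b)^2\le\sqrt k\,S(Y_2)+12k$. The triangle inequality in $\ell^2$ now yields
\begin{equation}\label{eq:step2}
\beta\le S(Y_1)+S(Y_2)+5\sqrt k+3kg/m .
\end{equation}

\emph{Step 3.} By the hypotheses, each of $g/\sqrt m$, $\sqrt g$, $\sqrt k$ and $kg/m$ is at most $g/\sqrt K$. So \eqref{eq:step1} and \eqref{eq:step2} give
\[
g\lesssim\|\rho H\|+S(Y_1)+S(Y_2)+g/\sqrt K .
\]
For $K$ large enough, the last term can be absorbed on the left, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:balanced}]
Take $K$ from Lemma \ref{lem:detect} and put $\eps_0=(50K)^{-2}$. We first remove the pairs with small $g_c$ by shrinking $O$, and then show that no nontrivial pair is left.

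\emph{Step 1.} Start with $O=[n]$. Suppose that some $c$ has $G_c\ne0$ and $g_c<K\sqrt k$. Let $U$ be the set of indices of the nonzero rows of $G_c$, so that $|U|\le K^2k+2$. Replace $O$ by $O'=O\setminus U$, and recompute all the data for $O'$. Up to $2k+2$ such steps remove at most $12K^2k^2\le n/5$ points, so $|O|\ge4n/5$ during these steps.

We claim that each step lowers the nonnegative integer
\[
\dim\LL_O+\dim(V_O/T_O),
\]
which is at most $2k+1$ at the start. Restriction of forms maps $\LL_O$ onto $\LL_{O'}$, and $V_{O'}/T_{O'}$ injects into $V_O/T_O$. So neither summand increases. Suppose that neither decreases. The form $x^\tr G_cx$ depends only on the coordinates in $U$, so it vanishes on $T_{O'}$. As $\LL_O\to\LL_{O'}$ is injective, it vanishes on $T_O$. As $V_O=T_O+V_{O'}$, it then vanishes on $V_O$. But $V_O$ projects onto $\R^U$ because $O'$ is nonempty. Hence $G_c=0$, a contradiction.

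The process therefore stops at a set $O$ of size $m\ge4n/5\ge K^2k^2$ for which every $c$ has either $G_c=0$ or $g_c\ge K\sqrt k$.

\emph{Step 2.} Suppose that some $G_c$ is nonzero, so that $\sigma=\sum_cg_c>0$. Let $Y$ be a standard Gaussian vector in $\LL_O$. Then
\[
\mathbb E\,|\langle Y,H_c\rangle|=\sqrt{2/\pi}\,\|\rho H_c\|,\qquad \mathbb E\,\|Y\|\le\sqrt{k+1}.
\]
Since $|\langle Y,H_c\rangle|\le S_c(Y)$, averaging Lemma \ref{lem:spread} over $Y$ gives
\[
\sum_c\|\rho H_c\|\le12\sqrt k\,m^{-1/4}\sigma .
\]
The same lemma bounds each of $\sum_cS_c(Y_1)$ and $\sum_cS_c(Y_2)$ by $6\sqrt k\,m^{-1/4}\sigma$. The pairs with $G_c=0$ have $g_c=0$. Summing Lemma \ref{lem:detect} over the others, we obtain
\[
\sigma\le24K\sqrt k\,m^{-1/4}\sigma\le48K\sqrt{\eps_0}\,\sigma<\sigma .
\]
This is impossible. Hence every $G_c$ is zero, and all the partitions are trivial on $O$.
\end{proof}

\begin{rem}
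The order $\sqrt n$ in Theorem \ref{thm:balanced} is optimal. Let $[n]$ be an affine plane of order $q$. Pair each of the $q+1$ partitions into parallel lines $q$ times with the coarsest partition, and once with the finest. This list is balanced, and its forms span a space of dimension $q+1$. However, a partition into parallel lines is trivial on no set with more than $q=\sqrt n$ points. We do not claim that this list comes from a curve of solutions.
\end{rem}

\section{Exceptional Circulations}

\subsection{The relation at a cut}
Roberts' continuum shows what the cuts look like.

\begin{eg}
Let $\G=(1,1,1,1,-\frac12)$, so that $L(\G)=4$. For $a^2-b^2=2$ and $ab\neq0$, the vectors
\[
z=(a,-a,b,-b,0),\qquad w=(a,-a,-b,b,0)
\]
solve \eqref{eq:main}. They are physical when $a$ is real and $b$ is imaginary \cite{Roberts}. As $a\to0$ there is a cut with $P=125|3|4$ and $Q$ the coarsest partition, and indeed $L_P(\G)=0$. As $a\to\infty$ with $b/a\to1$ there is a cut with $P=13|24|5$ and $Q=14|23|5$. Here $L_P(\G)+L_Q(\G)=2+2=L(\G)$.
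\end{eg}

\begin{thm}\label{thm:cut}
If $\G$ is admissible and $(P,Q)$ is a cut of a curve of solutions, then $F_{P,Q}(\G)=0$.
\end{thm}

\begin{proof}
Let the cut come from $(p,h)$, and let $t$ be a local parameter at $p$. We work in $\C((t^{1/2}))$ and replace $(z,w)$ by $(t^{-h}z,t^hw)$. This preserves \eqref{eq:main}. Call a scalar or vector \emph{small} if all its entries have positive order, and write $\equiv$ for equality up to a small term. Now $z_{ij}$ is small if $i\sim_Pj$, and $1/z_{ij}$ is small otherwise. The same holds for $w$ and $Q$.

Put $(x,y)=\sum_i\G_ix_iy_i$. Let $\alpha_P$ be the operator that replaces each entry of a vector by its $\G$-weighted mean over its block of $P$. This is defined because $\G$ is admissible. It is a projection with constant coefficients, self-adjoint for $(\ ,\ )$. Define $\alpha_Q$ in the same way.

The vector $z-\alpha_Pz$ is small. For a block $B$ of $P$, the equations give
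\[
\sum_{i\in B}\G_iw_i=\sum_{i\in B,\ j\notin B}\frac{\G_i\G_j}{z_{ij}},
\]
so $\alpha_Pw$ is small too. By symmetry, $w-\alpha_Qw$ and $\alpha_Qz$ are small.

For every vector $x$, the first equation in \eqref{eq:main} gives
\[
(x,w)=\sum_{i<j}\G_i\G_j\frac{x_i-x_j}{z_{ij}} .
\]
For $x=\alpha_Pz$, the fraction is $0$ when $i\sim_Pj$ and is $\equiv1$ otherwise. Together with the symmetric computation, this shows that
\[
(z,w)=L(\G),\quad(\alpha_Pz,w)\equiv L(\G)-L_P(\G),\quad(z,\alpha_Qw)\equiv L(\G)-L_Q(\G).
\]
Expanding $(z-\alpha_Pz,\,w-\alpha_Qw)\equiv0$, we obtain
\[
F_{P,Q}(\G)+(\alpha_Pz,\alpha_Qw)\equiv0 .
\]

It remains to show that $(\alpha_Pz,\alpha_Qw)$ is small. The constant linear map $x\mapsto(x-\alpha_Px,\ \alpha_Qx)$ sends $z$ to a small vector. It has a constant left inverse on a complement of its kernel. Hence $z=z_0+z'$, where $z'$ is small, $\alpha_Pz_0=z_0$ and $\alpha_Qz_0=0$. Likewise $w=w_0+w'$, where $w'$ is small, $\alpha_Qw_0=w_0$ and $\alpha_Pw_0=0$. Self-adjointness gives $(z_0,\alpha_Qw)=0$ and $(\alpha_Pz',w_0)=0$. Therefore
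\[
(\alpha_Pz,\alpha_Qw)=(\alpha_Pz',\alpha_Qw')\equiv0 .
\]
So the constant $F_{P,Q}(\G)$ is small, which means that it is zero.
\end{proof}

\subsection{The codimension of the exceptional set}
The next lemma says that a large group of vortices cannot keep its shape along a curve of solutions.

\begin{lem}\label{lem:rigid}
Let $\G$ be admissible and let $C$ be a curve of solutions. There is no set $O\subset[n]$ with $|O|\ge4n/5$ on which both partitions of every cut of $C$ are trivial.
\end{lem}

\begin{proof}
Suppose that $O$ is such a set. At each point of $\overline C$, all the $z_{ij}$ with $i\ne j$ in $O$ have the same order. So their ratios are constant, and the same holds for the $w_{ij}$. Let $f$ be one of these $z_{ij}$, and replace $(z,w)$ by $(z/f,fw)$ at each point of $C$. Then for $i\in O$,
\[
z_i=\varphi+\zeta_i,\qquad w_i=\psi+\chi\,\omega_i ,
\]
where $\varphi,\psi,\chi$ are functions on $C$, the $\zeta_i$ and $\omega_i$ are constants, and the $\zeta_i$ are distinct.

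For $j\notin O$ put $y_j=z_j-\varphi$. For $p\in C$ consider the rational function
\[
R_p(\zeta)=\sum_{j\notin O}\frac{\G_j}{\zeta-y_j(p)} .
\]
The first equation in \eqref{eq:main} says that
\[
R_p(\zeta_i)=\psi(p)+\chi(p)\,\omega_i-\sum_{j\in O\setminus\{i\}}\frac{\G_j}{\zeta_i-\zeta_j}\qquad(i\in O).
\]
So the vectors $(R_p(\zeta_i))_{i\in O}$ lie in a fixed space of dimension at most three. Any four of the $R_p$ therefore have a nontrivial linear combination that vanishes at all the $\zeta_i$. This combination also vanishes at infinity, and it has at most $4(n-|O|)\le|O|$ poles, all simple. Hence it is zero.

The functions $R_p$ thus span a finite-dimensional space, so together they have finitely many poles. Each $y_j(p)$ is a pole of $R_p$, so every $y_j$ is constant. In the original coordinates, all the ratios $z_{ij}/f$ are now constant. Since $z_{12}=1$, all the $z_{ij}$ are constant. By \eqref{eq:main}, first $w$ and then $z$ is constant. This is impossible on a curve.
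\end{proof}

\begin{thm}\label{thm:main}
Let $\eps=\eps_0/2$ and $n\ge2$. Let $\Sigma_n\subset\C^n$ be the union of those intersections of partition quadrics that have codimension greater than $\eps\sqrt n$. Then $\mathcal S_\G$ is finite for every admissible $\G\notin\Sigma_n$.
\end{thm}

\begin{proof}
Let $\G$ be admissible, and suppose that $\mathcal S_\G$ contains a curve $C$. By Theorem \ref{thm:cut}, $\G$ lies in the intersection of the quadrics $F_{P,Q}=0$ over the cuts of $C$. It suffices to show that every irreducible component $X$ of this intersection has codimension $r>\eps\sqrt n$.

Suppose that $r=0$. Then $F_{P,Q}=0$ for every cut, so each pair of indices is joined by exactly one of $P$ and $Q$. If $P$ is the coarsest partition, then $Q$ is the finest. Otherwise choose $i\not\sim_Pj$. Every index is separated by $P$ from $i$ or from $j$, and is therefore joined to that index by $Q$. As $i\sim_Qj$, the partition $Q$ is the coarsest and $P$ is the finest. Neither case is a cut. So $C$ has no cuts, which contradicts Lemma \ref{lem:rigid} with $O=[n]$.

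Suppose that $1\le r\le\eps\sqrt n$. The cuts are balanced by Lemma \ref{lem:balancing}. Lemma \ref{lem:tangent}, applied to $X$, gives a subspace $T$ that satisfies the hypotheses of Theorem \ref{thm:balanced} with $k=2r$. That theorem produces a set $O$ which is excluded by Lemma \ref{lem:rigid}.
\end{proof}

\subsection{Special families of circulations}\label{sec:applications}

\begin{cor}
Let $n\ge2$.
\begin{enumerate}
\item Let $X\subset\C^n$ be irreducible of codimension at most $\eps\sqrt n$. Then the exceptional vectors in $X$ lie in a proper closed subset of $X$.
\item If $\G$ is admissible and $\Q(\G_1,\dots,\G_n)$ has transcendence degree at least $n-\eps\sqrt n$, then $\mathcal S_\G$ is finite.
\item Let $A\subset\C$ be a finite set with $|A|\ge2n^{2n}$. Then the proportion of exceptional vectors in $A^n$ is at most $(2n^{2n}/|A|)^{\eps\sqrt n}$.
\end{enumerate}
\end{cor}

\begin{proof}
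The set $\Sigma_n$ is closed, is defined over $\Q$, and has dimension less than $n-\eps\sqrt n$. This proves (1) and (2).

For (3), let $\mathcal Y_0=\{\C^n\}$. Let $\mathcal Y_{j+1}$ consist of the irreducible components of all the intersections $Y\cap\{F_{P,Q}=0\}$, where $Y\in\mathcal Y_j$ and $F_{P,Q}$ does not vanish identically on $Y$. The members of $\mathcal Y_j$ have codimension $j$. There are at most $n^{2n}$ pairs of partitions, so by B\'ezout's inequality the degrees of these members sum to at most $(2n^{2n})^j$.

Let $\G$ be exceptional and lie on some $Y\in\mathcal Y_j$ with $j\le\eps\sqrt n$. By Theorem \ref{thm:main}, some partition quadric contains $\G$ and does not contain $Y$. So $\G$ lies on a member of $\mathcal Y_{j+1}$. By induction, it lies on a member of $\mathcal Y_r$ with $r=\lfloor\eps\sqrt n\rfloor+1$. By the Schwartz--Zippel bound for varieties, an irreducible variety of dimension $d$ and degree $e$ contains at most $e|A|^d$ points of $A^n$. The proportion is therefore at most $(2n^{2n}/|A|)^r$.
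\end{proof}

\end{document}
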